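\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaB}{Lemma B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\HM{\widehat{\mathit{HM}}_\bullet}
\newcommand\HF{\mathbf{HF}^-}
\newcommand\CF{\mathbf{CF}^-}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

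\title{The monopole category in genus one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Bloom for surfaces of genus one and two: the monopole category of the surface is equivalent to the category generated by the Heegaard tori in its symmetric product, and each handlebody corresponds to its torus. In every genus, we show that finitely many handlebodies split-generate the monopole category, which gives a pairing theorem along any connected separating surface. The equivalence comes from a combinatorial rigidity theorem for theta series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The structure equation of \cite{bloom} makes it possible to count monopoles, reducible ones included, on a cobordism with several incoming ends. Bloom developed it in order to define, with Baldwin, an $A_\infty$-category of 3-manifolds bounding a surface, and he conjectured that this is the Fukaya category underlying Heegaard Floer homology. We prove the first two cases of the conjecture. Section \ref{sec:cob} establishes exact triangles and generation in the monopole category of any surface. Section \ref{sec:theta} is purely combinatorial and may be read on its own. Section \ref{sec:handle} applies it to both categories. The Appendix collects what we need about closed 3-manifolds. The three subsections below state the results, outline the method, and discuss earlier work.

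\subsection{Two categories}

Let $\F=\Z/2$ and $R=\F[[U]]$. Our $A_\infty$-categories are $\F$-linear and ungraded. We write $\hom$ for a morphism complex, $\Hom$ for its homology, $\Tw$ for twisted complexes, and $\Pi\Tw$ for their split closure \cite{seidel}. A closed, connected, oriented surface $\Sigma$ of genus $g$ determines two categories.
\begin{itemize}
\item An object of the {\em monopole category} $\cM(\Sigma)$ is a compact, connected, oriented 3-manifold with boundary $-\Sigma$. The complex $\hom(Y_0,Y_1)$ is the completed monopole Floer complex $\hat C(-Y_0\cup Y_1)$. The map $\mu_k$ counts monopoles over an associahedron of metrics. (Reversing the orientation of every object gives the convention of \cite{bloom}.)
\item An object of $\cF(\Sigma)$ is a Heegaard torus $\mathbb{T}_\alpha\subset\Sym^g(\Sigma)$. The complex $\hom(\mathbb{T}_\alpha,\mathbb{T}_\beta)$ is $\CF(\alpha,\beta)$, with coefficients in $R$. The map $\mu_k$ counts holomorphic $(k+1)$-gons, weighted by $U$ raised to their multiplicity at a basepoint.
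\end{itemize}

\begin{theorem}\label{thm:main}
If $\Sigma$ has genus one or two, there is a quasi-equivalence
$$\Pi\Tw\cM(\Sigma)\simeq\Pi\Tw\cF(\Sigma)$$
which takes every handlebody to an object isomorphic to its Heegaard torus.
\end{theorem}

This is a theorem of Atiyah--Floer type which includes all higher compositions. It is not limited to Heegaard splittings. Every 3-manifold bounding $\Sigma$ determines an object of the Fukaya category, and the monopole Floer homology of a union is the Floer homology of the two objects. The passage from handlebodies to arbitrary 3-manifolds works in all genera.

\begin{theorem}\label{thm:gen}
For every $\Sigma$, the category $\cM(\Sigma)$ is split-generated by a full subcategory $\cG$ consisting of finitely many handlebodies. Consequently, for all $Y_0$ and $Y_1$, composition is a quasi-isomorphism
$$\hom(Y_0,\cG)\otimes_{\cG}\hom(\cG,Y_1)\longrightarrow\hat C(-Y_0\cup Y_1),$$
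where $\otimes_\cG$ is the $A_\infty$ tensor product.
\end{theorem}

We do not prove the conjecture in genus three or more, and we claim only $\F$-linearity for the equivalence.

\subsection{The view from theta series}

We never compare monopoles with holomorphic curves. Instead, we twist a standard handlebody along one curve if $g=1$, and along three disjoint curves if $g=2$. In the direction of increasing twisting, two such handlebodies form an L-space and compositions are defined by negative definite cobordisms. In both theories the map $\mu_2$ is then forced by gradings, and it is the multiplication of theta series. These series are coordinates on the Tate curve if $g=1$, and on one of Mumford's degenerating abelian surfaces \cite{mumford} if $g=2$, though we will not use this geometry.

Gradings do not force the higher maps to vanish. They do force $\mu_{2j+2}$ to act on monomials by $U^{-j}$ times their product, or by zero. We compute the corresponding Hochschild cohomology on the cells of a periodic triangulation of $\mathbb{R}^g$. It vanishes unless $g=2$ and $j=1$, where a symmetry of order three removes the remaining obstruction. So the directed parts of the two categories agree. Exact triangles and a localization argument recover everything else.

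\subsection{Earlier work}

The groups $\HM$ and $\HF$ of a closed 3-manifold are isomorphic, by Kutluhan, Lee and Taubes \cite{klt}, and by Colin, Ghiggini and Honda \cite{cgh} together with Taubes \cite{taubes}. These theorems do not address the maps $\mu_k$. We use them only to import two calculations, listed in the Appendix. See \cite{manolescu} for a recent account of the relation between the theories.

Bloom \cite{bloom} announces split-generation by handlebodies, through the surgery triangle, as joint work with Baldwin. To our knowledge no proof has appeared. The statement of Theorem \ref{thm:gen} and the idea of using the triangle are theirs. Lin \cite{lin} develops higher compositions in monopole Floer theory and applies them to connected sums, and Wang \cite{wang} proves a gluing theorem along tori for perturbed equations. The model for all such pairing theorems is bordered Heegaard Floer homology \cite{lot}.

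On the symplectic side, Lekili and Perutz \cite{lp} identified the relative Fukaya category of the torus with perfect complexes on the Tate curve. The idea that a homogeneous coordinate ring controls an $A_\infty$-structure through Hochschild cohomology is due to Polishchuk \cite{polishchuk}. Our localization step imitates Serre's description of coherent sheaves as graded modules modulo torsion.

\section{Cobordisms}\label{sec:cob}

On a rational homology sphere we use the absolute $\mathbb{Q}$-gradings, shifted so that the generators of $\HM(S^3)=R$ and $\HF(S^3)=R$ have degree zero. Suppose that $W$ is negative definite, that $b_1(W)=0$, and that its boundary consists of rational homology spheres. For a spin$^c$ structure $\fs$ on $W$, we put
$$\deg(W,\fs)=\tfrac14\left(c_1(\fs)^2+b_2(W)\right).$$

\subsection{Families}

\begin{definition}
A {\em tree-like cobordism} is a compact, connected, oriented 4-manifold with one outgoing boundary component and any number of incoming ones, possibly none. Cutting it along disjoint, connected, separating hypersurfaces gives tree-like pieces.

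An {\em unbroken family} is a polytope of cylindrical-end metrics and generic perturbations. At a facet, one neck may become infinitely long, and the facet is then a product of families on the two pieces. A {\em family} is a product of unbroken families on the pieces of a cut. We write $\partial Q$ for the sum of the facets of a family $Q$.
\end{definition}

The following is the analytic framework in which the monopole category is defined. It combines the compactness and gluing theory of \cite[\S\S24--26]{km} with the structure equation for tree-like bigraphs \cite[\S4.3]{bloom}, which permits edges with empty source. See also \cite{kmos,bloomlink,lin}.

\begin{theorem}\label{thm:families}
A family $Q$ on a tree-like cobordism $W$ from $N_1,\dots,N_r$ to $N$ defines a map
$$m(Q):\hat C(N_1)\otimes\dots\otimes\hat C(N_r)\to\hat C(N)$$
with the following properties.
\begin{enumerate}
\item We have $\partial\, m(Q)+m(Q)\,\partial=m(\partial Q)$, and the map of a product is the composite of the maps of its factors.
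\item If $Q$ is a point and $r=1$, then $m(Q)$ induces $\HM(W)$. If $Q$ is a point and $r=0$, then it represents $\HM(W-B^4)(1)$.
\item The map is a sum over spin$^c$ structures $\fs$. Suppose that $W$ is negative definite, that $b_1(W)=0$, and that all ends and cuts are rational homology spheres. Then (1) holds for each $\fs$ separately, and the $\fs$-term has degree $\deg(W,\fs)+\dim Q$.
\end{enumerate}
\end{theorem}

We call a sum of one-dimensional families a {\em path}. Any two metrics on $W$, broken or not, are joined by a path, and any closed path is the boundary of a sum of two-dimensional families. Indeed, shortening the infinite necks one at a time reduces both statements to the case of unbroken metrics, and these form a convex set.

\subsection{Morphisms}

Let $W(Y_0,\dots,Y_k)$ be the cobordism defining $\mu_k$. It is obtained from the product of $\Sigma$ with a polygon by attaching the manifolds $Y_i\times[0,1]$ along alternate sides.

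Let $X$ be a cobordism from $Y_0$ to $Y_1$ which is a product along $\Sigma$. After smoothing corners, $X$ has the single outgoing end $-Y_0\cup Y_1$. It therefore defines a cycle $[X]\in\hom(Y_0,Y_1)$. Given cobordisms $X_i$ from $Y_{i-1}$ to $Y_i$, with composite $X$, we may use them to fill incoming ends. By construction,
\begin{align}
W(Y_0,\dots,Y_k)\cup X_1\cup\dots\cup X_k&=X,\label{eq:fill}\\
W(Z,Y_0,\dots,Y_k)\cup X_1\cup\dots\cup X_k&=(-Z\times[0,1])\cup X.\label{eq:fillZ}
\end{align}
So on homology, $\mu_2([X_1],[X_2])$ is the class of the composite, and multiplication by $[X]$ on either side is an ordinary cobordism map.

In particular, the classes $[Y\times[0,1]]$ are units. If a manifold is listed twice among the objects, with different auxiliary data, then the two copies are isomorphic. Thus $\cM(\Sigma)$ is independent of these data up to quasi-equivalence, and we are free to choose them conveniently.

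\subsection{Triangles}

A {\em surgery triple} $(Y_0,Y_1,Y_2)$ consists of the surgeries with slopes $\infty,n,n+1$ on a framed knot in the interior of $Y_0$. This notion is invariant under cyclic permutation. Let $X_i$ be the 2-handle cobordism from $Y_{i-1}$ to $Y_i$.

\begin{proposition}\label{prop:triangle}
For any surgery triple, $Y_2$ is isomorphic to $\Cone([X_1])$ in $\Tw\cM(\Sigma)$.
\end{proposition}

\begin{proof}
Put $f_i=[X_i]$. The composite $X_1\cup X_2$ contains a sphere of square $-1$. Let $S\cong S^3$ be the boundary of its neighborhood, with a metric of positive scalar curvature as in \cite[\S5]{kmos}. Then $\hat C(S)=R$ with zero differential. Any metric on the neighborhood contributes $\sum_{n\in\Z}U^{n(n+1)/2}=0$, and any path contributes zero by parity. So $m$ vanishes on points and paths which are broken along $S$.

Choose a path on $X_1\cup X_2$ from the broken metric \eqref{eq:fill} to one broken along $S$. It gives an element $h$ with $\mu_1(h)=\mu_2(f_1,f_2)$, so $(h,f_2)$ is a closed morphism $\Cone(f_1)\to Y_2$. By the Yoneda lemma, it suffices to show that for every object $Z$ the induced map
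\begin{equation}\label{eq:conemap}
(H,F_2):\Cone(F_1)\to\hat C(-Z\cup Y_2)
\end{equation}
is a quasi-isomorphism. Here $F_i=\mu_2(\,\cdot\,,f_i)$ and $H=\mu_3(\,\cdot\,,f_1,f_2)+\mu_2(\,\cdot\,,h)$.

The manifolds $-Z\cup Y_i$ form a closed surgery triple. By \eqref{eq:fillZ}, we have $F_i=m(q_i)$ for broken metrics $q_i$ on its two cobordisms. Likewise $H=m(Q)$ for a path $Q$ on their composite, running from $q_1\times q_2$ to a metric broken along $S$. Kronheimer, Mrowka, Ozsv\'ath and Szab\'o construct data $(q_1',q_2',Q')$ of this kind for which the map \eqref{eq:conemap} is a quasi-isomorphism. This is their proof of the exact triangle \cite[\S5]{kmos}, in the form of \cite[Lemma 4.2]{osbranched}; see also \cite{bloomlink}. After replacing $Z$ by a copy, we may assume that we use their metrics and perturbations on the three closed manifolds.

Join $q_i$ to $q_i'$ by a path $k_i$, and put $K_i=m(k_i)$. The path $Q+Q'+k_1\times q_2+q_1'\times k_2$ may be closed up by a path broken along $S$. Filling it in gives a map $G$ with
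$$\partial G+G\partial=H+H'+F_2K_1+K_2F_1'.$$
Now $(x,y)\mapsto(x,y+K_1x)$ is an isomorphism $\Cone(F_1')\to\Cone(F_1)$. Its composite with $(H,F_2)$ is homotopic to $(H',F_2')$ through $(G,K_2)$. So $(H,F_2)$ is a quasi-isomorphism too.
\end{proof}

\subsection{Generation}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $C$ be a compression body with outer boundary $-\Sigma$ and connected inner boundary $\Sigma'$ of genus $h$. We claim that the objects of the form $Y=C\cup_{\Sigma'}Y'$ are split-generated by finitely many handlebodies. The first statement of the theorem is the case $C=\Sigma\times[0,1]$. We induct on $h$.

If $h=0$, then $Y=H\#N$ for a fixed handlebody $H$ and a closed manifold $N$. Consider the class of all $N$ for which $H\#N$ lies in the triangulated envelope of $H$. It contains $S^3$. By Proposition \ref{prop:triangle}, it contains the third member of a surgery triple whenever it contains the other two. By Lemma B of the Appendix, it contains every $N$.

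Now let $h>0$. The twists in a chain of $2h$ curves on $\Sigma'$ satisfy $(\tau_1\cdots\tau_{2h})^{8h+4}=1$. Let $\gamma_1,\dots,\gamma_\ell$ be the curves of this word. Place them on successive levels of a collar of $\Sigma'$, with later curves closer to $\Sigma$. Let $Y^i$ be the result of $(-1)$-surgery on the first $i$ curves, relative to the surface framing. By Proposition \ref{prop:triangle}, the cone of the 2-handle morphism $Y^{i-1}\to Y^i$ is the $0$-surgery on $\gamma_i\subset Y^{i-1}$. This manifold contains the compression body obtained from $C$ by compressing $\gamma_i$. There are finitely many such compression bodies, and each has connected inner boundary of genus $h-1$. So it suffices to show that the composite $Y\to Y^\ell$ is zero. For then $Y\oplus Y^\ell$ is an iterated extension of the $\ell$ cones.

The composite is $[X]$, where $X$ is $Y\times[0,1]$ with all the handles attached. Inside $X$ lies the Lefschetz fibration $V\to D^2$ with fiber $\Sigma'$ and vanishing cycles $\gamma_i$. Its boundary is $\Sigma'\times S^1$. We have $b^+(V)>0$, since $V$ contains the Milnor fiber of $x^2+y^{2h+1}+z^{8h+4}$. By the composition law, $[X]$ is the image under $\HM(X-V)$ of the class $\psi\in\HM(\Sigma'\times S^1)$ defined by $V$.

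Consider the component of $\psi$ in a spin$^c$ structure $\ft$. If $c_1(\ft)$ is non-zero on $\Sigma'$, then $\ft$ does not extend over $X-V$, because $\Sigma'$ bounds there. If $c_1(\ft)$ is non-zero on a torus $\gamma\times S^1$, then the Floer group vanishes by the adjunction inequality. Otherwise $\ft$ is the torsion structure. Since $b^+(V)>0$, the component maps to zero in $\overline{\mathit{HM}}_\bullet$ \cite[\S3.5]{km}, so it is killed by a power of $U$. It therefore vanishes by (A2) of the Appendix. Hence $[X]=0$.

Finally, the composition map in the theorem is a quasi-isomorphism when $Y_1\in\cG$. This property of $Y_1$ passes to cones and summands.
\end{proof}

\subsection{Heegaard tori}\label{sec:tori}

We recall the corresponding facts about $\cF(\Sigma)$. We use cut systems whose curves are exact for a fixed Liouville form on the complement of the basepoint. All diagrams are then weakly admissible, so the polygon counts of \cite[\S8]{osdisks} and \cite[\S4]{osbranched} converge over $R$. Non-transverse tuples are perturbed in the usual way \cite{seidel}.

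By handleslide invariance \cite{osdisks}, two cut systems for the same handlebody $H$ give isomorphic objects. We denote either one by $H$. The algebra $\End(H)$ is $R\otimes\Lambda^*\F^g$, which is a local ring.

\begin{definition}
Three handlebodies form an {\em elementary triple} if they have cut systems which share $g-1$ curves, and the three remaining curves meet pairwise once on the torus obtained by compressing the shared ones. We order them cyclically so that they form a surgery triple.
\end{definition}

\begin{lemma}\label{lem:elem}
Let $(H,H',H'')$ be an elementary triple. In both $\Tw\cM(\Sigma)$ and $\Tw\cF(\Sigma)$, the object $H''$ is the cone of a morphism which generates $\Hom(H,H')\neq0$ as a module over $\End(H)$.
\end{lemma}

\begin{proof}
In $\cM(\Sigma)$, we use the morphism of Proposition \ref{prop:triangle}. In $\cF(\Sigma)$, we use the top generator $\Theta$ of $\HF(\#^{g-1}S^1\times S^2)$. In the standard diagram its product with the next top generator $\Theta'$ vanishes \cite[\S9]{osprop}, so $\Theta'$ gives a closed morphism $\Cone(\Theta)\to H''$. For every test object, the induced map is a quasi-isomorphism modulo $U$ by \cite[\S4]{osbranched}. The complexes are free of finite rank over $R$, so it is a quasi-isomorphism.

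In either theory, composing with the morphism is the map of a 2-handle from $\#^gS^1\times S^2$ to $\#^{g-1}S^1\times S^2$. This handle cancels a 1-handle, so the map is surjective.
\end{proof}

\section{Theta series}\label{sec:theta}

From now on $g$ is $1$ or $2$. If $g=1$, let $P$ be an annulus and let $\alpha_1$ be one boundary circle. If $g=2$, let $P$ be a pair of pants with oriented boundary circles $\alpha_1,\alpha_2,\alpha_3$, and let $\rho$ be a rotation of order three permuting them. Write $E$ for the set of indices $e$ of the $\alpha_e$.

Put $L=H_1(P;\Z)$ and $\Lambda=H^1(P;\Z)$, and write $\xi_e=\xi(\alpha_e)$. So $\Lambda$ is $\Z$, or else the lattice of triples with $\xi_1+\xi_2+\xi_3=0$. The walls $\xi_e\in\Z$ cut $\Lambda\otimes\mathbb{R}$ into unit intervals or unimodular triangles. We call the closed simplices of this triangulation {\em cells}. The set of vertices is $\Lambda$.

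\subsection{Monomials}

\begin{definition}
A {\em monomial} is a symbol $x=t^az^vU^m$ with $a\in\Z^E$, $v\in L$, and $m\in\Z$. Its {\em type} is $a$, and this is {\em positive} if every $a_e\geq1$. Its {\em order} at $\xi\in\Lambda$ is
$$\nu_\xi(x)=m-\xi(v)+\sum_e a_e\,\frac{\xi_e(\xi_e-1)}2.$$
The monomial is {\em regular} if all its orders are non-negative.
\end{definition}

The group of monomials is generated by the elements
$$x_{e,n}=t_e\,z^{n\alpha_e}\,U^{n(n+1)/2},\qquad\nu_\xi(x_{e,n})=\tfrac12(n-\xi_e)(n-\xi_e+1).$$
These are regular, and the order vanishes exactly when $\xi_e\in\{n,n+1\}$. The lattice $\Lambda$ acts by the automorphisms
$$\lambda\cdot t_e=x_{e,\lambda_e},\qquad\lambda\cdot z^v=z^vU^{\lambda(v)},\qquad\lambda\cdot U=U.$$
Then $\lambda\cdot x_{e,n}=x_{e,n+\lambda_e}$ and $\nu_{\xi+\lambda}(\lambda\cdot x)=\nu_\xi(x)$. In type $a$, the exponent $v$ is translated by $\sum a_e\lambda_e\alpha_e$. For positive $a$, this action on $L$ is free and has finitely many orbits.

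\begin{lemma}\label{lem:normal}
A monomial of positive type is regular if and only if it is a product of monomials $x_{e,n}$ and a non-negative power of $U$.
\end{lemma}

\begin{proof}
Such products are regular. Conversely, let $x=t^az^vU^m$ be regular. Among the products of the $x_{e,n}$ with the same $a$ and $v$, choose one, $y$, with least exponent of $U$. Let $p_e$ be the largest index $n$ of a factor $x_{e,n}$ of $y$, and let $q_e-1$ be the smallest.

Moving two indices for the same $e$ toward each other preserves $v$, so minimality gives $p_e\leq q_e$. If $g=2$, we may also raise a smallest index for every $e$, or lower a largest index for every $e$. These moves change the exponent of $U$ by $\sum q_e$ and $-\sum p_e$. Hence $\sum p_e\leq0\leq\sum q_e$. In either genus, there is therefore a vertex $\xi$ with $p_e\leq\xi_e\leq q_e$ for all $e$. Then $\nu_\xi(y)=0$, so $x=U^{\nu_\xi(x)}y$.
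\end{proof}

In particular, there are finitely many regular monomials with a given positive type and a given exponent of $U$. Also, the {\em zero set} $\{\xi:\nu_\xi(y)=0\}$ of a regular monomial of positive type is either empty or the vertex set of a cell. Every cell $\sigma$ occurs. Let $[p_e,q_e]$ be the range of $\xi_e$ on $\sigma$, and take
$$y_\sigma=\prod_e\left(x_{e,p_e}\,x_{e,q_e-1}\right)^3.$$
This has type $d=(6,\dots,6)$, and $\lambda\cdot y_\sigma=y_{\sigma+\lambda}$.

\begin{lemma}\label{lem:ore}
Let $y$ be regular of positive type, and let $x$ have non-negative order on the zero set of $y$. Then $xy^n$ is regular for large $n$.
\end{lemma}

\begin{proof}
There are positive constants $c$ and $c'$ with $\nu_\xi(y)\geq c(1+|\xi|^2)$ off the zero set, and $\nu_\xi(x)\geq-c'(1+|\xi|^2)$ everywhere.
\end{proof}

\begin{definition}
For positive $a$, a {\em theta series} of type $a$ is a $\Lambda$-invariant formal sum of regular monomials of type $a$, with coefficients in $\F$. These form a free $R$-module $A_a$ of finite rank. Multiplication gives maps $A_a\otimes A_b\to A_{a+b}$.
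\end{definition}

Let $\theta_1,\dots,\theta_s\in A_d$ be the sums of the $y_\sigma$ over the finitely many $\Lambda$-orbits of cells.

\begin{lemma}\label{lem:finite}
For positive $a$, the module $\bigoplus_{n\geq0}A_{a+nd}$ is finitely generated over the polynomial ring $R[\theta_1,\dots,\theta_s]$.
\end{lemma}

\begin{proof}
Let $T_a$ be the span of the regular monomials $t^az^vU^0$. These are products of the $x_{e,0}$ and $x_{e,-1}$. So the ring $T=\bigoplus_{n\geq0}T_{nd}$ is generated by $T_d$, and the $T$-module $\bigoplus_nT_{a+nd}$ is generated by $T_a$. Discarding the terms with $\nu_0>0$ gives multiplicative maps $A_a\to T_a$. The kernel is $UA_a$, because an orbit on which $\nu_0$ is positive consists of monomials all of whose orders are positive.

We claim that every monomial $x\in T$ of positive type is nilpotent modulo the ideal generated by the images of the $\theta_i$. We induct on the size of its zero set, which spans a cell $\sigma\ni0$. Let $\theta_i$ be the series containing $y_\sigma$. The image of $y_\sigma\theta_i$ is the sum of $y_\sigma^2$ and terms $y_\sigma y_{\sigma'}$, where $\sigma'$ is another translate of $\sigma$ containing $0$. These terms have smaller zero sets. So $y_\sigma$ is nilpotent modulo the ideal. By Lemma \ref{lem:ore}, $y_\sigma$ divides a power of $x$ in $T$, which proves the claim.

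Thus $T$ is finite over $\F[\theta_1,\dots,\theta_s]$. So are $\bigoplus_nT_{a+nd}$ and its submodule $\bigoplus_nA_{a+nd}/U$. Now apply Nakayama's lemma to each $R$-module $A_{a+nd}$.
\end{proof}

\subsection{Strings}

If $g=1$, let $B=\{0,1\}$. If $g=2$, let $B\subset\Z^3$ be the union of $\{0,1\}\times\{2,3\}\times\{4,5\}$ and its two cyclic rotations. Put $I=B+\Z d$, and say that the elements of $B+nd$ have {\em level} $n$. We have chosen $I$ for three properties. Each level contains a translate of the cube $\{0,1\}^E$. The difference $k'-k$ is positive whenever $k'$ has higher level than $k$. If $g=2$, then $\rho$ acts freely on $I$.

\begin{definition}
The {\em theta category} $\cA$ has object set $I$. It has $\cA(k,k')=A_{k'-k}$ if $k'$ has higher level than $k$, it has $\cA(k,k)=\F$, and it has no other morphisms. Composition is multiplication, and all other $\mu_n$ vanish.
\end{definition}

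\begin{definition}
A {\em string} of length $n\geq1$ consists of elements $k_0,\dots,k_n\in I$ of strictly increasing level, together with regular monomials $x_i$ of type $k_i-k_{i-1}$. For $j\geq1$, let $C^n_j$ be the space of $\Lambda$-invariant $\F$-valued functions on strings of length $n$ which vanish unless $U^{-j}x_1\cdots x_n$ is regular.
\end{definition}

We regard $c\in C^n_j$ as the operation
$$x_1\otimes\dots\otimes x_n\longmapsto c(x_1,\dots,x_n)\,U^{-j}x_1\cdots x_n.$$
The Hochschild differential makes $C_j^*$ a complex. A monomial has finitely many factorizations into regular monomials of given positive types, so these operations extend to theta series.

\begin{definition}
A {\em homogeneous structure} is a sequence $\mu_{2j+2}\in C^{2j+2}_j$, for $j\geq1$, which satisfies the $A_\infty$-relations on strings when $\mu_2$ is multiplication and the odd maps are zero. If $g=2$, we also require it to be $\rho$-invariant.
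\end{definition}

\begin{theorem}\label{thm:rigid}
Every homogeneous structure defines an $A_\infty$-category isomorphic to $\cA$, by an isomorphism whose linear term is the identity.
\end{theorem}

\begin{proof}
Suppose that $\mu_{2j+2}$ is the first non-zero higher map. It is a cocycle, and by Proposition \ref{prop:vanish} below it is the coboundary of some $\phi\in C^{2j+1}_j$. The formal diffeomorphism $\mathrm{id}+\phi$ removes it, and the new maps still lie in the spaces $C^{2i+2}_i$. Invariance under $\rho$ is needed only when $j=1$. The composite of these diffeomorphisms stabilizes in each arity.
\end{proof}

\subsection{Cells}

It remains to prove the following.

\begin{proposition}\label{prop:vanish}
The complex $C_j$ is acyclic for $j\geq2$. If $g=1$, then $H^4(C_1)=0$. If $g=2$, then $H^4(C_1)$ has no non-zero $\rho$-invariant element.
\end{proposition}

For a cell $\sigma$, let $C_{j,\sigma}$ be the complex of all functions on strings, invariant or not, which vanish unless $U^{-j}x_1\cdots x_n$ has non-negative order at the vertices of $\sigma$. If $\tau$ is a face of $\sigma$, then $C_{j,\sigma}\subset C_{j,\tau}$. Let $D^p$ be the $\Lambda$-invariant part of $\prod_{\dim\sigma=g-p}C_{j,\sigma}$. It is a finite sum of complexes $C_{j,\sigma}$, one for each orbit of cells.

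\begin{lemma}\label{lem:resolve}
The cellular boundary gives an exact sequence of complexes
$$0\to C_j\to D^0\to\dots\to D^g\to0.$$
\end{lemma}

\begin{proof}
Since $\Lambda$ acts freely on strings, we may check exactness one string at a time, ignoring invariance. Put $x=U^{-j}x_1\cdots x_n$, and extend $\xi\mapsto\nu_\xi(x)$ affinely over each cell. The result $\nu$ is convex, because $x$ has positive type. Let $K$ be the union of the cells on which $\nu\geq0$. The part of $D^\bullet$ belonging to our string is the complex of locally finite chains on $K$.

If $x$ is regular, then $K=\mathbb{R}^g$. The homology is then $\F$, in $D^0$, and this is the part of $C_j$ belonging to the string. Otherwise, the complement $O$ of $K$ is the open star of the set of vertices where $\nu<0$. Both $O$ and the non-empty convex set $\{\nu<0\}$ deformation retract to the full subcomplex on these vertices, so $O$ is contractible. By Poincar\'e duality, restriction from $\mathbb{R}^g$ to $O$ is an isomorphism on locally finite homology. Hence $K$ has no locally finite homology.
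\end{proof}

Suppose that $\sigma$ has vertices $\xi^1,\dots,\xi^r$. Extend them to the vertices $\xi^1,\dots,\xi^{g+1}$ of a top cell. By unimodularity, the orders at these vertices are dual to a basis $u_1,\dots,u_{g+1}$ for the group of monomials of type zero. We have $U=u_1\cdots u_{g+1}$. The monomials of type zero with non-negative order on $\sigma$ span the ring
$$S_\sigma=\F[u_1,\dots,u_r,u_{r+1}^{\pm1},\dots,u_{g+1}^{\pm1}].$$

\begin{lemma}\label{lem:local}
The group $H^q(C_{j,\sigma})$ is the space of $q$-vector fields on $S_\sigma$ of weight $U^{-j}$, and passing to a face is localization. This space is zero for $j\geq2$. For $j=1$ it has the basis
$$U^{-1}\bigwedge_{i\in J}u_i\frac{\partial}{\partial u_i},\qquad\{1,\dots,r\}\subset J\subset\{1,\dots,g+1\},\quad|J|=q.$$
\end{lemma}

\begin{proof}
We use two linear categories with object set $I$, both graded by the group of monomials. The morphisms of $\mathsf P$ are spanned by the identities and the strings of length one. The morphisms from $k$ to $k'$ in $\mathsf Q$ are spanned by all monomials of type $k'-k$ with non-negative order on $\sigma$, whatever the levels.

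The complex $C_{j,\sigma}$ is the part of weight $U^{-j}$ in the normalized Hochschild complex of $\mathsf P$ with coefficients in $\mathsf Q$. There are no $0$-cochains of this weight, because $U^{-j}\notin S_\sigma$.

By Lemma \ref{lem:ore}, the $\mathsf P$-module $\mathsf Q(\,\cdot\,,k)$ is the direct limit of the representable modules $\mathsf P(\,\cdot\,,k+nd)$ under multiplication by $y_\sigma$. It is therefore flat. Since $y_\sigma$ is invertible in $\mathsf Q$, we also get $\mathsf Q\otimes_{\mathsf P}\mathsf Q=\mathsf Q$. So tensoring the bar resolution of $\mathsf P$ with $\mathsf Q$ on both sides gives a projective bimodule resolution of $\mathsf Q$. It follows that $\mathsf P$ and $\mathsf Q$ have the same Hochschild cohomology with coefficients in any graded $\mathsf Q$-bimodule.

For each $e$, some $x_{e,n}$ has order zero on $\sigma$. So all objects of $\mathsf Q$ are isomorphic, with endomorphism ring $S_\sigma$. By the Koszul resolution, the Hochschild cohomology of this ring is the exterior algebra on its derivations, compatibly with localization of the coefficients. Finally, consider a monomial multiple of $\bigwedge_{i\in J}u_i\,\partial/\partial u_i$. For it to be defined over $S_\sigma$, the exponent of each $u_i$ with $i\leq r$ must be at least $-1$ if $i\in J$, and at least $0$ otherwise. This gives the stated basis.
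\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
Lemma \ref{lem:resolve} gives a spectral sequence with $E_1^{p,q}=H^q(D^p)$ which converges to $H^{p+q}(C_j)$. By Lemma \ref{lem:local}, it vanishes if $j\geq2$. If $j=1$, it is supported in $p\leq g$ and $q\leq g+1$. This settles the case $g=1$.

Let $g=2$. Taking $\rho$-invariants is exact over $\F$, and there are two terms of total degree four. The term $E_1^{2,2}$ belongs to the vertex $0$, whose ring is $\F[U][L]$. It is the wedge product of $\partial/\partial U$ with the space $\Lambda/2\Lambda$ of invariant vector fields in $z$. The rotation fixes no non-zero element of this space.

The term $E_1^{1,3}$ has one generator for each of the three orbits of edges, and $\rho$ permutes them. Its only non-zero invariant is their sum. A triangle has one edge in each orbit, and its 3-vector field localizes to the generator for each edge. So this sum is the image under $d_1$ of an invariant element of $E_1^{0,3}$.
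\end{proof}

\section{Handlebodies}\label{sec:handle}

Identify $-\Sigma$ with the boundary of $H_0=P\times[0,1]$. For $k\in\Z^E$, let $H_k$ be the result of $(-1/k_e)$-surgery on a copy of each $\alpha_e$ pushed into $H_0$, relative to the surface framing. Equivalently, $H_k$ is $H_0$ with its boundary reparameterized by $\prod\tau_e^{k_e}$. Here $\tau_e$ is the Dehn twist about $\alpha_e$ of the appropriate handedness.

Throughout this section, $\cC$ denotes either $\cF(\Sigma)$ or the full subcategory of handlebodies in $\cM(\Sigma)$.

\subsection{Elementary triples}

\begin{lemma}\label{lem:closure}
Let $\cS$ be a set of handlebodies which contains the third member of an elementary triple whenever it contains the other two. If $\cS$ contains $H_k$ for all $k$ in a translate of $\{0,1\}^E$, then it contains every handlebody.
\end{lemma}

\begin{proof}
After applying a product of twists, we may assume that the cube is $\{0,1\}^E$. If $g=1$, the statement is the connectedness of the Farey triangulation.

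Let $g=2$. Call a non-separating curve {\em full} if $\cS$ contains every handlebody in which it bounds a disk. Such handlebodies correspond to slopes on the compressed torus. So a curve is full as soon as $\cS$ contains two of them at distance one.

Suppose that two full curves $a$ and $b$ meet once. They span a punctured torus, whose complement is another one. If $c$ is a non-separating curve in the complement, then the cut systems $(c,a)$ and $(c,b)$ show that $c$ is full. Exchanging the two tori, every non-separating curve in the first is full too. In particular, twisting $b$ about $a$, in either direction, gives a full curve.

It follows that a chain of five full curves remains full after a twist about any of its members. These twists generate the mapping class group. So one full chain makes every non-separating curve full, and it remains to find one.

Let $\beta_e$ be the double of the arc in $P$ which joins the two boundary circles other than $\alpha_e$, and let $f\neq e$. The curve $\beta_e$ bounds in both $H_0$ and $\tau_eH_0$. The corresponding slopes $\beta_f$ and $\tau_e\beta_f$ meet once, so $\beta_e$ is full. The pair $\tau_fH_0$ and $\tau_f\tau_eH_0$ shows in the same way that $\tau_f\beta_e$ is full. Then the cut systems $(\alpha_e,\beta_e)$ and $(\alpha_e,\tau_f\beta_e)$ show that $\alpha_e$ is full. So $\alpha_1,\beta_3,\alpha_2,\beta_1,\alpha_3$ is a full chain.
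\end{proof}

\subsection{The directed part}

\begin{proposition}\label{prop:directed}
There is a cohomologically unital $A_\infty$-functor $\iota:\cA\to\cC$ with $\iota(k)=H_k$ which induces an isomorphism $A_{k'-k}\to\Hom(H_k,H_{k'})$ whenever $k'$ has higher level than $k$.
\end{proposition}

\begin{proof}
We show that the morphisms which raise the level have a homogeneous structure as a minimal model.

{\em Spin$^c$ structures.} Let $a=k'-k$ be positive, and put $|a|=\sum a_e$. The cobordism $V_a$ from $H_k$ to $H_{k'}$ is $P\times D^2$ with $(-1)$-framed handles attached along $a_e$ copies of each $\alpha_e$. Write $e(i)$ for the index of the curve carrying the $i$th handle. Then $H_2(V_a)$ is the kernel of the surjection
$$\Z^{|a|}\to L,\qquad\mathbf n\mapsto v(\mathbf n)=\sum n_i\alpha_{e(i)},$$
with the negative of the standard form, and $H^2(V_a)=\Z^{|a|}/\Lambda$. Cancelling the 1-handles exhibits $V_a$ as a plumbing of spheres. If $g=1$, it is a chain of $a_1-1$ spheres of square $-2$. If $g=2$, it is a sphere of square $-3$ joined to three such chains, of lengths $a_e-1$.

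Let $\fs_{\mathbf n}$ be the spin$^c$ structure on $V_a$ whose Chern class is represented by the cochain $c=(2n_i+1)$. Every spin$^c$ structure arises in this way, and $\mathbf n$ is unique up to $\Lambda$. The restriction to the boundary depends only on $v=v(\mathbf n)$, and we call it $\ft_v$. We have $\ft_v=\ft_{v'}$ exactly when $v$ and $v'$ lie in one orbit of the action of $\Lambda$ in type $a$.

Associate to $\mathbf n$ the monomial $x_{\mathbf n}=\prod x_{e(i),n_i}=t^az^vU^m$. Then $|c|^2=8m+|a|$. The component of $c$ orthogonal to $H_2(V_a)$ depends only on $a$ and $v$. So there is a function $\kappa_a$ with
\begin{equation}\label{eq:degree}
\deg(V_a,\fs_{\mathbf n})=\kappa_a(v)-2m.
\end{equation}

Now let $k_0,\dots,k_n$ have increasing levels, with differences $a^1,\dots,a^n$ summing to $a$. By \eqref{eq:fill}, the cobordism $W=W(H_{k_0},\dots,H_{k_n})$ is the complement of the $V_{a^i}$ in $V_a$. So it is negative definite with $b_1(W)=0$. The restriction $H^2(V_a)\to H^2(W)$ is surjective, with kernel the image of $\bigoplus H_2(V_{a^i})$. Hence the spin$^c$ structures on $W$ are the tuples $(v_1,\dots,v_n)\in L^n$ modulo the diagonal action of $\Lambda$. Such a tuple restricts to the $\ft_{v_i}$ on the incoming ends and to $\ft_{\sum v_i}$ on the outgoing end. By \eqref{eq:degree}, its degree is $\kappa_a(\sum v_i)-\sum\kappa_{a^i}(v_i)$.

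{\em Homology.} For each pair $k,k'$, take one copy of the $\ft_v$-summand of $\hom(H_k,H_{k'})$ for every $v\in L$. Label its elements of degree $\kappa_a(v)-2m$ by $t^az^vU^m$, where $m\in\frac12\Z$. The lattice $\Lambda$ permutes the copies. This agrees with its action on labels, because translating $\mathbf n$ by $\lambda$ fixes $\fs_{\mathbf n}$ and sends $x_{\mathbf n}$ to $\lambda\cdot x_{\mathbf n}$. The original complex is the space of invariant formal sums. On the copies indexed by $v_1,\dots,v_n$, define $\mu_n$ using only the corresponding spin$^c$ structure on $W$, with values in the copy indexed by $\sum v_i$. These maps satisfy the $A_\infty$-relations, and they induce the original maps on invariant sums.

By (A1) of the Appendix, the homology of each copy has rank one over $\F[U]$, with its generator in the greatest of the degrees \eqref{eq:degree}. By Lemma \ref{lem:normal}, the homology therefore has exactly one basis element for each regular monomial.

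{\em Products.} A negative definite filling with $b_1=0$ gives a non-zero class in each spin$^c$ structure, by \cite[\S39.1]{km} and \cite[\S9]{osabs}. So $x_{\mathbf n}$ is the class of $(V_a,\fs_{\mathbf n})$. The monomial $U^mx_{\mathbf n}$ is the class obtained by blowing up $m$ times, with $c_1=3$ on each exceptional sphere. By \eqref{eq:fill} and the composition law, the product of two such classes is the class of the glued filling. In $\cF(\Sigma)$, we are using Zemke's theorem that the triangle map in a given spin$^c$ structure is the graph cobordism map of $W$ \cite{zemke}. Thus $\mu_2$ is multiplication of monomials.

{\em Higher products.} In $\cM(\Sigma)$, the $\fs$-term of $\mu_n$ has degree $\deg(W,\fs)+n-2$ by Theorem \ref{thm:families}. In $\cF(\Sigma)$, we have just seen this for $n=2$. The general case follows because a class of polygons is a juxtaposition of classes of triangles, the Maslov index is additive, and $\mu_n$ counts classes of index $2-n$. So in both cases $\mu_n$ multiplies the labels and then multiplies by $U^{1-n/2}$.

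If $g=2$, we put the basepoint at a fixed point of $\rho$ and use an invariant Liouville form. Since $\rho$ acts freely on $I$, we may choose curves, metrics, almost complex structures and perturbations for one tuple in each orbit and transport them to the others. All the maps are then $\rho$-invariant.

Now transfer the $A_\infty$-structure to homology, using contractions which preserve the spin$^c$ decomposition, are homogeneous, and are chosen equivariantly. The transferred maps have the same effect on labels and the same symmetries. The homology has only integral exponents of $U$, so the odd maps vanish. We obtain a homogeneous structure, together with a quasi-isomorphism from it to the level-raising part of $\cC$. All these maps extend to formal sums, since $W$ is negative definite and the complexes are bounded above in degree. By Theorem \ref{thm:rigid}, we may replace the homogeneous structure by $\cA$. Finally, we extend over the identities of $\cA$ using a strictly unital model of $\cC$ \cite[\S2]{seidel}.
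\end{proof}

\subsection{Localization}

Let $\cN\subset\Tw\cA$ consist of the objects $Z$ such that $\Hom(k,Z)=0$ for all $k$ of sufficiently low level. This subcategory is defined without reference to Floer theory. Let $\Tw\cA/\cN$ be the quotient in the sense of \cite{drinfeld}, whose homology category is the Verdier quotient.

\begin{proposition}\label{prop:localize}
The functor $\iota$ induces a quasi-equivalence $\Tw\cA/\cN\simeq\Tw\cC$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:directed}, the map
\begin{equation}\label{eq:low}
\Hom(Z_1,Z)\to\Hom(\iota Z_1,\iota Z)
\end{equation}
is an isomorphism whenever all levels occurring in $Z_1$ lie below all levels occurring in $Z$. By Lemmas \ref{lem:elem} and \ref{lem:closure}, the handlebodies of any single level generate $\Tw\cC$. So $\iota Z\cong0$ for every $Z\in\cN$, and $\iota$ descends to the quotient. Its image generates, so it suffices to prove that it is fully faithful there.

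Call a morphism $Z_1\to Z$ with cone in $\cN$ a {\em replacement} of $Z$. We claim that every $Z$ has replacements supported in arbitrarily low levels.

First let $Z=k$. For $m\geq1$, form the Koszul complex of $\theta_1^m,\dots,\theta_s^m$:
$$K=\left((k-smd)\to\dots\to(k-md)^{\oplus s}\to k\right).$$
For $k'$ of low level, $\Hom(k',K)$ is a graded piece of the Koszul homology of one of finitely many modules as in Lemma \ref{lem:finite}. This homology is finitely generated and is killed by each $\theta_i^m$, so it vanishes in high degrees. Hence $K\in\cN$. The terms of $K$ other than $k$ then form a replacement of $k$, lying at least $m$ levels lower.

Next suppose that the claim holds for $Z$ and $Z'$, and let $f:Z\to Z'$ be a morphism. Choose a low replacement $Z_1'\to Z'$, with cone $K'$. Then choose a replacement $Z_1\to Z$ so low that $\Hom(Z_1,K')=0$. The morphism $f$ lifts to $f_1:Z_1\to Z_1'$. By the five lemma, $\Cone(f_1)\to\Cone(f)$ is a replacement. This proves the claim.

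The morphisms from $Z$ to $Z'$ in the quotient are the direct limit of $\Hom(Z_1,Z')$ over all replacements $Z_1$ of $Z$. By the claim, those supported below the levels of $Z'$ are cofinal. For each of them, \eqref{eq:low} gives $\Hom(Z_1,Z')\cong\Hom(\iota Z_1,\iota Z')\cong\Hom(\iota Z,\iota Z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:localize} to both choices of $\cC$, and pass to split closures. By Theorem \ref{thm:gen}, we obtain a quasi-equivalence $\Phi:\Pi\Tw\cM(\Sigma)\to\Pi\Tw\cF(\Sigma)$. It satisfies $\Phi(H_k)\cong H_k$ for $k\in I$.

Let $\cS$ be the set of handlebodies with $\Phi(H)\cong H$. Suppose that two members of an elementary triple $(H,H',H'')$ lie in $\cS$. After a cyclic permutation, they are $H$ and $H'$. Let $f$ and $\Theta$ be the morphisms of Lemma \ref{lem:elem} in the two categories. Then $\Phi(f)$ and $\Theta$ generate the same non-zero module over the local ring $\End(H)$ of $\cF(\Sigma)$. So they differ by an automorphism of $H$, and their cones are isomorphic. Thus $H''\in\cS$. By Lemma \ref{lem:closure}, every handlebody lies in $\cS$.
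\end{proof}

\section*{Appendix: Closed 3-manifolds}

\subsection*{A. Two calculations}

The $R$-modules $\HM(N,\ft)$ and $\HF(N,\ft)$ are isomorphic \cite{klt,cgh,taubes}. For rational homology spheres, the isomorphism respects our absolute gradings \cite{cg,hr,ramos}. So the following statements hold in both theories.

\smallskip
\noindent(A1) {\em Let $V$ be a negative definite plumbing of spheres along a tree, in which the valence of each vertex is at most the absolute value of its weight. For each $\ft$, the Floer homology of $(\partial V,\ft)$ is free of rank one over $R$. The degree of its generator is the maximum of $\deg(V,\fs)$ over the extensions $\fs$ of $\ft$.}

This is \cite[Lemma 2.6 and Corollary 1.5]{osplumb}.

\smallskip
\noindent(A2) {\em For a closed surface $\Sigma'$ of genus $h\geq1$, the Floer homology of $\Sigma'\times S^1$ in the torsion spin$^c$ structure is a free $R$-module.}

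Jabuka and Mark \cite{jm} compute that $\widehat{\mathit{HF}}$ is free abelian of total rank $2^{2h}+2^h$. They also compute that $\mathit{HF}^\infty$ with coefficients in $\F$ has dimension $2^{2h-1}+2^{h-1}$ in each degree. So the rank of $\HF$ equals the dimension of $\widehat{\mathit{HF}}$ over $\F$, and there is no torsion summand. Characteristic two is essential here when $h\geq3$.

\subsection*{B. Surgery triples}

The next statement is used in \cite{lin}, where it is credited to Baldwin and Bloom and to Culler. We include a proof, based on Hoste's sewn-up link exteriors \cite{hoste}.

\begin{lemmaB}
Let $\cS$ be a class of closed, connected, oriented 3-manifolds. Suppose that it contains $S^3$, and that it contains the third member of a surgery triple whenever it contains the other two. Then it contains every such manifold.
\end{lemmaB}

\begin{proof}
We may take $\cS$ to be the smallest such class. For $N'\in\cS$, the class $\{N:N\#N'\in\cS\}$ satisfies the hypotheses. So $\cS$ is closed under connected sum.

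The boundary of any plumbing of spheres along a forest lies in $\cS$, by induction on the number of vertices. Indeed, changing the weight of a leaf or an isolated vertex by one gives a triple whose third member omits that vertex. Once the weight is $1$, the vertex can be blown down.

A circle bundle over a closed oriented surface of genus $h$ is surgery on a knot together with $h$ pairs of $0$-framed circles, each pair forming Borromean rings with the knot. Using the triples $(\infty,-1,0)$ on these circles, we reduce to integer surgeries on connected sums of trefoils. These bound plumbings along trees. So the circle bundle lies in $\cS$.

Now consider manifolds $N(J,Q)$ obtained by gluing the exterior of an oriented link $J\subset S^3$ to an oriented circle bundle $Q$ over a compact oriented surface, with fibers glued to oriented meridians. The surface may be disconnected. Every 3-manifold has this form, since integer surgery is the case in which the surface is a union of disks. If $J$ is an unlink, then $N(J,Q)$ is a connected sum of closed circle bundles and copies of $S^1\times S^2$, so it lies in $\cS$. In general, we induct on the number of crossings in a diagram of $J$.

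At a crossing, take a circle surrounding the two strands with linking number zero. Surgery on it with slope $\pm1$ changes the crossing. After surgery with slope $0$, its spanning disk closes up to a sphere which meets $J$ twice, with opposite signs. Cutting along this sphere shows that the new exterior of $J$ is the exterior of the oriented resolution $J_0$, with two meridional annuli identified. So the $0$-surgered manifold has the form $N(J_0,Q')$, and it lies in $\cS$ by induction. Membership in $\cS$ is therefore unaffected by crossing changes, and we may change $J$ to an unlink.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bloomlink} J.~Bloom, {\em A link surgery spectral sequence in monopole Floer homology}, Adv. Math. 226 (2011).

\bibitem{bloom} J.~Bloom, {\em The combinatorics of Morse theory with boundary}, arXiv:1212.6467.

\bibitem{cgh} V.~Colin, P.~Ghiggini and K.~Honda, {\em The equivalence of Heegaard Floer homology and embedded contact homology I--III}, Publ. Math. IH\'ES 139 (2024).

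\bibitem{cg} D.~Cristofaro-Gardiner, {\em The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).

\bibitem{drinfeld} V.~Drinfeld, {\em DG quotients of DG categories}, J. Algebra 272 (2004).

\bibitem{hoste} J.~Hoste, {\em Sewn-up $r$-link exteriors}, Pacific J. Math. 112 (1984).

\bibitem{hr} Y.~Huang and V.~Ramos, {\em An absolute grading on Heegaard Floer homology by homotopy classes of oriented 2-plane fields}, J. Symplectic Geom. 15 (2017).

\bibitem{jm} S.~Jabuka and T.~Mark, {\em On the Heegaard Floer homology of a surface times a circle}, Adv. Math. 218 (2008).

\bibitem{km} P.~Kronheimer and T.~Mrowka, {\em Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{kmos} P.~Kronheimer, T.~Mrowka, P.~Ozsv\'ath and Z.~Szab\'o, {\em Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

\bibitem{klt} \c{C}.~Kutluhan, Y.-J.~Lee and C.~Taubes, {\em HF = HM, I--V}, Geom. Topol. 24 (2020).

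\bibitem{lp} Y.~Lekili and T.~Perutz, {\em Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.

\bibitem{lin} F.~Lin, {\em Pin(2)-monopole Floer homology, higher compositions and connected sums}, J. Topol. 10 (2017).

\bibitem{lot} R.~Lipshitz, P.~Ozsv\'ath and D.~Thurston, {\em Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem{manolescu} C.~Manolescu, {\em From knots to four-manifolds}, arXiv:2601.05425.

\bibitem{mumford} D.~Mumford, {\em An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972).

\bibitem{osabs} P.~Ozsv\'ath and Z.~Szab\'o, {\em Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

\bibitem{osplumb} P.~Ozsv\'ath and Z.~Szab\'o, {\em On the Floer homology of plumbed three-manifolds}, Geom. Topol. 7 (2003).

\bibitem{osdisks} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. 159 (2004).

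\bibitem{osprop} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{osbranched} P.~Ozsv\'ath and Z.~Szab\'o, {\em On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005).

\bibitem{polishchuk} A.~Polishchuk, {\em Extensions of homogeneous coordinate rings to $A_\infty$-algebras}, Homology Homotopy Appl. 5 (2003).

\bibitem{ramos} V.~Ramos, {\em Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. 9 (2018).

\bibitem{seidel} P.~Seidel, {\em Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{taubes} C.~Taubes, {\em Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).

\bibitem{wang} D.~Wang, {\em Monopoles and Landau--Ginzburg models III: a gluing theorem}, arXiv:2010.04318.

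\bibitem{zemke} I.~Zemke, {\em Duality and mapping tori in Heegaard Floer homology}, J. Topol. 14 (2021).

\end{thebibliography}

\end{document}
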